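# Orthogonal Moments for Unobserved Heterogeneity in Unbalanced Panels: Distribution Functions, Quantiles and Policy Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a panel of fixed length, whether a functional of Unobserved Heterogeneity (UH) has a Neyman-orthogonal moment depends on special features of the likelihood. In the Gaussian value-added model, distribution functions, quantiles and the leading policy parameters have none. We show that the question has a single answer, common to all regular models, when panel length $T$ varies exogenously across units and $\mathbb P(T\ge t)$ is of order $t^{-a}$. The functional $\mathbb E[r(\alpha)]$ has a relevant orthogonal moment *if and only if* $r$ belongs to the Sobolev space $H^a$, and the same condition characterizes root-$n$ estimability. The moment is an explicit series of jackknife corrections that requires neither the distribution of UH nor that of the errors. Consequently: (i) slopes and average effects in probit and other smooth models are root-$n$ estimable for every $a$; (ii) the gain from replacing the lowest-ranked units is root-$n$ estimable exactly when $a<3/2$; and (iii) distribution functions and quantiles are so exactly when $a<1/2$. Beyond these thresholds we find the minimax rates, which are polynomial. Unknown serial correlation leaves the characterization unchanged if $a<2$ and rules out every nonlinear $r$ if $a\ge2$. Extensions allow attrition to depend on past outcomes or on the UH.

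**Keywords:** Debiased Inference; Unobserved Heterogeneity; Unbalanced Panels; Minimax Rates.

***JEL classification:*** C13; C14; C23; C25.

## 1. Introduction

Many questions about teachers, firms, hospitals and neighborhoods concern the distribution of an unobserved unit effect $\alpha$. Researchers want to know how many units fall below a standard, what replacing the worst five percent would achieve, or how a covariate affects outcomes on average. Since each effect is measured with noise, inference on these quantities has to be protected against errors in the estimated distribution of Unobserved Heterogeneity (UH).

Argañaraz and Escanciano (2025), henceforth AE, characterize the moments that give this protection. A relevant Neyman-orthogonal moment for $\psi=\mathbb E[r(\alpha)]$ must be a finite-variance solution of
$$\mathbb E[g(Z)\mid\alpha]=r(\alpha)-\psi .$$
Their characterization does not say when this equation can be solved. With a fixed number of periods the known answers are model-specific and often negative. In the Gaussian value-added model, AE prove that $r$ must be analytic. This excludes cumulative distribution functions (CDFs), quantiles and the policy parameters of that literature, which they leave for future work.

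This paper solves the equation for panels whose length $T$ varies across units. The distribution of $T$ is held fixed as the number of units $n$ grows, so the typical unit stays short and its effect is never estimated consistently. We take $T$ to be exogenous, with $\mathbb P(T\ge t)$ of order $t^{-a}$ for some $a>0$. The mean length is finite if $a>1$.

Our main result is that a relevant orthogonal moment exists if and only if $r$ has $a$ square-integrable derivatives. Necessity holds in every regular parametric model, even one whose likelihood is known. Sufficiency needs no likelihood: it is enough that $\alpha$ be a smooth function of a unit-level mean. Thus the distinction between logit and probit, or between Gaussian errors and unknown heteroskedastic ones, has no bearing on which functionals are regular. The main consequences are these.

| Parameter | Root-$n$ estimable | Minimax rate above the threshold |
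|---|---|---|
| Slopes and smooth average effects | for every $a$ | no threshold |
| Gain from replacing the bottom units | iff $a<3/2$ | $n^{-2/(2a+1)}$ |
| CDFs and quantiles | iff $a<1/2$ | $n^{-1/(2a+1)}$ |

At each threshold the rate is $(\log n/n)^{1/2}$. The range $a<3/2$ includes Zipf's law, $a\approx1$, which describes the sizes of firms (Axtell, 2001). The estimators in the last two rows need no knowledge of $a$ and remain valid under unknown serial correlation. For general functionals, serial correlation creates one further threshold, at $a=2$.

Some restriction on $T$ is indispensable. If $T$ is bounded, the nonexistence result of AE continues to apply. If $T$ may depend on $\alpha$ arbitrarily, the equation must be solved at each length separately, and unbalancedness is of no help. We cover two intermediate cases. Orthogonal moments still exist when attrition depends on past outcomes. When each unit has its own tail index, arbitrarily correlated with $\alpha$, smooth functionals are estimable at nearly the parametric rate and CDFs at a polynomial rate. We do not prove that these last two rates are optimal.

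Section 2 discusses related work, and Section 3 gives examples and the idea of the argument. Section 4 states the existence results. Section 5 constructs the moments, and Section 6 develops inference. Section 7 returns to the examples, and Section 8 concludes. Proofs are in the Supplementary Appendix.

## 2. Literature Review

The paper relates to three strands of work: panel data, deconvolution, and unbiased simulation.

For fixed $T$, functional differencing (Bonhomme, 2012) and the theory of AE, which builds on van der Vaart (1991), reduce robust inference to integral equations. Their solvability is delicate. With two binary outcomes, only logistic errors give positive information on the slope (Chamberlain, 2010), while further special distributions do so with more periods (Davezies, D'Haultfœuille and Mugnier, 2023). Average effects are typically only partially identified (Chernozhukov et al., 2013).

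Large-$T$ methods are more general, but they let panel length grow with $n$. See Hahn and Newey (2004), Dhaene and Jochmans (2015), and Beyhum et al. (2026). For CDFs and quantiles, the corrections of Jochmans and Weidner (2024) require $n/T^4\to0$ and a smooth density of UH. Lee, Baćak and Kennedy (2025) allow unequal numbers of binomial trials, with error bounds that depend on their harmonic mean. They suggest that fine features should instead be learned from the long units, which is how our estimator works. Lee and Kennedy (2026) study minimax rates for smooth binomial mixing densities. In our setting the harmonic mean of the lengths stays bounded.

Deconvolution with Gaussian errors of fixed variance has logarithmic rates (Fan, 1991). With known errors whose characteristic function decays polynomially, Sobolev conditions and the threshold $1/2$ for CDFs are familiar (Dattner, Goldenshluger and Juditsky, 2011; Söhl and Trabs, 2012). Delaigle and Meister (2008) show that, with known heteroskedastic errors, the average squared characteristic function governs the rate. For Gaussian means that average is of order $|\xi|^{-2a}$ in our setting, which suggests our thresholds in this special case. Our results need neither a convolution structure nor known errors.

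From simulation we borrow the removal of bias by a randomly truncated telescoping sum (McLeish, 2011; Rhee and Glynn, 2015). Its combination with half-sample differences is known as antithetic multilevel Monte Carlo (Blanchet, Glynn and Pei, 2019). The variance orders of those differences for kinks and indicators are also known (Bujok, Hambly and Reisinger, 2015; Giles and Haji-Ali, 2019). Lemaire and Pagès (2017) add Richardson extrapolation to reduce bias. Our higher-order differences also reduce variance, and we pair them with frequency truncation to reach exactly $H^a$.

The closest precedents for our characterization concern simulating an $f(p)$-coin from a $p$-coin. There, exponential tails of the number of tosses correspond to analytic $f$ (Nacu and Peres, 2005), and polynomial tails to Hölder classes of noninteger order (Holtz, Nazarov and Peres, 2011). Theorem 1 is a finite-variance counterpart of the latter result for general statistical models, multivariate UH and every $a>0$.

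## 3. Examples, Functionals and Heuristics

### 3.1. Value-Added with Unequal Group Sizes

Unit $i$ is observed through $T_i$ students, patients or workers:
$$Y_{it}=\alpha_i+\varepsilon_{it},\qquad t=1,\dots,T_i .$$
The usual analysis takes the errors to be Gaussian and the group size to be independent of $\alpha_i$ (Gilraine, Gu and McMillan, 2020). We keep the second assumption and drop the first. Each unit may have its own error distribution, related to $\alpha_i$ in any way.

### 3.2. Nonlinear Panel Data Models

Let $Y_{it}=(y_{it},X_{it})$, where the binary outcome $y_{it}$ equals one with conditional probability $\Phi(\alpha_i+X_{it}'\theta)$. The covariates may be arbitrarily correlated with $\alpha_i$. The pair $(\alpha_i,\theta)$ maximizes the unit's expected log-likelihood, so it is again a smooth function of a unit-level mean.

### 3.3. Target Functionals

Besides $\theta$ and averages $\mathbb E[r(\alpha)]$, we study the CDF $F(z)$ of a scalar effect, its quantile $z_\varphi$, and the policy parameter
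$$\psi_\varphi=-\mathbb E[\alpha\mathbf 1\{\alpha<z_\varphi\}]=\min_z\big\{\mathbb E(z-\alpha)_+-\varphi z\big\}.\tag{3.1}$$
When effects are centered, $\psi_\varphi$ is the gain from replacing the bottom fraction $\varphi$ of units with average ones. As AE show, the function $r$ that matters is an indicator for CDFs and quantiles, and the hinge $(z_\varphi-\alpha)_+$ for $\psi_\varphi$.

### 3.4. The Idea of the Main Result

Let $\hat\alpha_t$ estimate a unit's effect from its first $t$ observations. Put $\Delta_0=r(\hat\alpha_1)$ and
$$\Delta_j=r(\hat\alpha_{2^j})-\tfrac12\big\{r(\hat\alpha^{(1)}_{2^{j-1}})+r(\hat\alpha^{(2)}_{2^{j-1}})\big\},\qquad j\ge1,\tag{3.2}$$
where the superscripts refer to the two halves of the first $2^j$ observations. This is the half-panel jackknife correction. The means of the $\Delta_j$ telescope to $\mathbb E[r(\alpha)]$.

The $j$th mean can be estimated from the fraction $2^{-ja}$ of units that are long enough. Total variance is therefore of order $n^{-1}\sum_j2^{ja}\mathbb E\Delta_j^2$. Since $\Delta_j$ is a second difference of $r$ at scale $2^{-j/2}$, this sum resembles the squared $H^a$ norm of $r$.

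Conversely, $t$ observations cannot resolve $\alpha$ below scale $t^{-1/2}$. The part of $r$ at that scale must be supplied by units of length about $t$ or more, and this forces the same sum to be finite.

## 4. Existence of Relevant Orthogonal Moments

**Notation:** For a random variable, $\|\cdot\|_2$ is the root mean square, and $L_2$ is the space of square-integrable functions of the data. The space $H^s(\mathbb R^q)$ has squared norm $\int(1+|\xi|^2)^s|\hat r(\xi)|^2d\xi$, where $\hat r$ is the Fourier transform. The space $H^s(\mathcal A)$ consists of restrictions to $\mathcal A$, normed by the infimum over extensions. A map is *$k$-smooth* if it has bounded continuous derivatives of orders $1,\dots,k$. Generic positive constants are $c$ and $C$, and $x\asymp y$ means $cy\le x\le Cy$.

### 4.1. Model and Regularity

A unit has a latent type $U$, a potential history $Y_1,Y_2,\dots$, and a length $T\ge1$. The UH of interest, $\alpha\in\mathbb R^q$, is a function of $U$. We observe $n$ independent and identically distributed (iid) copies of $Z=(T,Y_1,\dots,Y_T)$.

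**Assumption 1 (Panel Length).** *$T$ is independent of $(U,Y_1,Y_2,\dots)$, and $G(t):=\mathbb P(T\ge t)\asymp t^{-a}$ for some $a>0$. The function $G$ is otherwise unknown.*

Sufficiency is proved in the following nonparametric model, indexed by an integer $k\ge2$.

**Assumption 2 (Histories).** *Let $W_t=w(Y_t)$ for a known function $w$ with values in a separable Hilbert space. Put $\mu=\mathbb E[W_1\mid U]$ and $\bar W_t=t^{-1}\sum_{s\le t}W_s$.*

*(i) Given $U$, the history is strictly stationary if $k=2$, and iid if $k\ge3$.*

*(ii) $\mathbb E[\|\bar W_t-\mu\|^p\mid U]\le Ct^{-p/2}$ for all $t$, where $p=2(q+k)$.*

*(iii) $\alpha=A(\mu)$ for a known $k$-smooth map $A$.*

*(iv) $\alpha$ has a Lebesgue density bounded by $C$.*

In the value-added example $w$ and $A$ are the identity. For iid histories, (ii) follows from a bound on the conditional $p$th moment of $W_1-\mu$, by the Marcinkiewicz–Zygmund inequality. Necessity is proved in a much smaller model.

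**Assumption 3 (Regular Likelihood).** *$U=\alpha$ takes values in a bounded Lipschitz domain $\mathcal A\subset\mathbb R^q$. Its density $\eta$ is unknown, and the true density $\eta_0$ is bounded above and away from zero. Given $\alpha$, the $Y_t$ are iid with known positive density $f(y\mid\alpha)$. On a neighborhood of the closure of $\mathcal A$:*

*(i) $f$ is infinitely differentiable in $\alpha$, and $\int(\partial_\alpha^\nu f)^2/f$ is bounded for each multi-index $\nu$;*

*(ii) distinct values of $\alpha$ give distinct distributions, and the Fisher information is nonsingular.*

### 4.2. Relevant Orthogonal Moments

A *path* varies either the distribution of $T$ or that of $(U,Y_1,Y_2,\dots)$. It stays in the model with uniform constants, and the induced distribution of $Z$ is differentiable in quadratic mean with some score $s$. We write $\psi_0$ for the true value of $\psi$.

**Definition 1.** *A mean-zero $g\in L_2$ is a relevant orthogonal moment for $\psi$ if $\mathbb E[gs]=d\psi/d\tau$ along every path.*

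This is the characterization in Theorem 1 of AE, with their constant normalized to one and $T$ regarded as part of the outcome. For $\psi=\mathbb E[r]$, where $r$ is a function of $U$, the paths that reweight $U$ or $T$ give the equations
$$\mathbb E[g\mid U]=r-\psi_0,\qquad \mathbb E[g\mid T]=0.\tag{4.1}$$
The efficiency bound is the infimum of $\mathbb E g^2$ over relevant orthogonal moments. Under Assumption 3, we call $\psi$ *root-$n$ estimable* if, for some estimator, $\sqrt n(\hat\psi-\psi)$ is asymptotically tight uniformly over a sup-norm neighborhood of $\eta_0$.

### 4.3. Main Result

**Theorem 1.** *Let Assumption 1 hold.*

*(i) Suppose Assumption 2 holds with some $k>a$. Let $r\in H^a(\mathbb R^q)$, and let $R$ be a real $k$-smooth function with $\mathbb ER(\mu)^2\le C$. Then $\psi=\mathbb E[r(\alpha)+R(\mu)]$ has a relevant orthogonal moment. If $R=0$, its variance is at most $C\|r\|_{H^a}^2$. If $r=0$, Assumption 2(iv) is not needed.*

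*(ii) Suppose Assumption 3 holds. For every $g\in L_2$, the function $\alpha\mapsto\mathbb E[g\mid\alpha]$ belongs to $H^a(\mathcal A)$, with norm at most $C\|g\|_2$.*

Every regular likelihood satisfies Assumption 2, so the two parts meet.

**Corollary 1.** *Let Assumptions 1 and 3 hold, and let $\psi=\mathbb E[r(\alpha)]$ with $r$ square integrable. The following are equivalent:*

*(a) $\psi$ has a relevant orthogonal moment;*

*(b) $\psi$ is root-$n$ estimable;*

*(c) $r\in H^a(\mathcal A)$.*

*In that case the efficiency bound is $\asymp\|r-\psi_0\|^2_{H^a(\mathcal A)}$, with constants that do not depend on $r$.*

**Remark 1.** Locally, an indicator belongs to $H^a$ if and only if $a<1/2$, and a hinge if and only if $a<3/2$. This gives the thresholds in the Introduction. The likelihood affects only the constants in the efficiency bound.

### 4.4. Serial Correlation and Arbitrary Heterogeneity

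For $a<2$ we may take $k=2$, so Theorem 1(i) allows serial dependence. For $a\ge2$ it assumes independence over time. Some such restriction is necessary.

**Theorem 2.** *Let Assumption 1 hold, and let $Y_t=\alpha+\varepsilon_t$. The unknown density of $\alpha$ is bounded above and away from zero on a bounded interval $\mathcal A$. Given $\alpha$, the errors are centered, stationary and Gaussian, with unknown autocovariances $\gamma_s(\alpha)$ satisfying $\sum_s|\gamma_s(\alpha)|\le C$. Suppose the true errors are iid standard normal, and let $r$ be square integrable.*

*If $a<2$, then $\mathbb E[r(\alpha)]$ has a relevant orthogonal moment if and only if $r\in H^a(\mathcal A)$. If $a\ge2$, it has one if and only if $r$ is affine almost everywhere.*

In particular, with unrestricted short-memory errors the variance of UH is a regular parameter exactly when $a<2$.

For very heavy tails a characterization is available with no regularity conditions at all. It relates inference on the population to prediction of the individual effect.

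**Theorem 3.** *Let Assumption 1 hold with $a<1$. Let the history be iid given an arbitrary $U$, and let $r=r(U)$ be square integrable. Then (4.1) has a solution in $L_2$ if and only if*
$$\sum_{j\ge0}2^{ja}\,\mathbb E\big[\operatorname{Var}(r\mid Y_1,\dots,Y_{2^j})\big]<\infty .$$

## 5. Construction of the Moments

Fix $k\ge2$ and put $t_j=2^{j+k-2}$. Define weights $\omega_i$ and $d_i$ by
$$\sum_{i=0}^{k-2}\omega_iz^i=\prod_{l=1}^{k-2}\frac{2^lz-1}{2^l-1},\qquad\sum_{i=0}^{k-1}d_iz^i=(z-1)\sum_{i=0}^{k-2}\omega_iz^i .$$
For a real function $Q$, the jackknife estimator of $Q(\mu)$ at level $j$ is
$$\mathcal J_jQ=\sum_{i=0}^{k-2}\omega_i\,Q(\bar W_{2^{i+j}}).$$
For $j\ge1$, split the first $t_j$ observations into $M=2^{k-1}$ consecutive blocks of length $2^{j-1}$. Let $x_1,\dots,x_M$ be the block means of $W$, and let $\bar x_S$ be their average over a subset $S$. Define
$$\mathcal D_jQ=\sum_{i=0}^{k-1}d_i\binom{M}{2^i}^{-1}\sum_{|S|=2^i}Q(\bar x_S).\tag{5.1}$$
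Given $U$, the statistic $\mathcal D_jQ$ has the same mean as $\mathcal J_jQ-\mathcal J_{j-1}Q$. Averaging over subsets makes it vanish *identically* on polynomials of degree below $k$, and this is what keeps its variance small. For $k=2$ it is the half-panel correction, which uses only consecutive observations.

**Algorithm for obtaining an orthogonal moment for $\psi=\mathbb E[r(\alpha)+R(\mu)]$:**

**Step 1:** Obtain $r_j$ by restricting $\hat r$ to $\{|\xi|\le2^{j/2}\}$, and put $R_j=r_j\circ A+R$.

**Step 2:** Compute, from the first $t_j$ observations,
$$\Delta_0=\mathcal J_0R_0,\qquad\Delta_j=\mathcal J_j(R_j-R_{j-1})+\mathcal D_jR_{j-1}\quad(j\ge1).\tag{5.2}$$

**Step 3:** With $\delta_j=\mathbb E\Delta_j$, set
$$g(Z,\psi)=\sum_{j\ge0}\frac{\mathbf 1\{T\ge t_j\}}{G(t_j)}(\Delta_j-\delta_j)+\sum_{j\ge0}\delta_j-\psi.\tag{5.3}$$

We call any statistics $\Delta_j=\Delta_j(Y_1,\dots,Y_{t_j})$ a *scheme* for a function of $U$ if $\sum_j\mathbb E[\Delta_j\mid U]$ converges to that function in mean square and
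$$\|\Delta\|_a^2:=\sum_{j\ge0}2^{ja}\,\mathbb E\Delta_j^2<\infty .$$

**Lemma 1.** *Under the conditions of Theorem 1(i), the statistics (5.2) are a scheme for $r(\alpha)+R(\mu)$. If $R=0$, then $\|\Delta\|_a\le C\|r\|_{H^a}$. If $r=0$, then $\|\Delta_j\|_2\le C2^{-jk/2}$.*

**Remark 2 (Global Robustness).** The statistics (5.2) are the same for every distribution in the model. The only nuisance parameters in (5.3) are the numbers $G(t_j)$ and $\delta_j$, which are estimated by sample means. For indicators and hinges Step 1 can be skipped, as Section 7.1 shows.

## 6. Debiased Inference

Let $I_{ij}=\mathbf 1\{T_i\ge t_j\}$, $N_j=\sum_iI_{ij}$ and $\hat\delta_j=N_j^{-1}\sum_iI_{ij}\Delta_{ij}$. Solving the sample version of (5.3) up to level $J$ gives
$$\hat\psi=\sum_{j\le J}\hat\delta_j,\qquad\hat\sigma^2=n\sum_{i=1}^n\Big(\sum_{j\le J}\frac{I_{ij}(\Delta_{ij}-\hat\delta_j)}{N_j}\Big)^2.\tag{6.1}$$
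Each correction is averaged over the units long enough to compute it, and the averages are added.

**Theorem 4.** *Let Assumption 1 hold. Let $\Delta$ be a scheme, $\psi_0=\sum_j\delta_j$ and $\sigma^2=\mathbb Eg(Z,\psi_0)^2$. Use in (6.1) all levels with $N_j\ge1$, an empty sum being zero. Then $\mathbb E(\hat\psi-\psi_0)^2\le C\|\Delta\|_a^2/n$ for every $n$, and*
$$\sqrt n(\hat\psi-\psi_0)\to_dN(0,\sigma^2),\qquad\hat\sigma^2\to_p\sigma^2 .$$

The usual normal confidence interval is therefore valid whenever $\sigma^2>0$.

## 7. Application to the Examples

### 7.1. CDFs, Quantiles and the Policy Parameter

Let $\mathcal P$ be the set of distributions that satisfy Assumptions 1 and 2 with $q=1$, $k=2$ and fixed constants, and under which $\alpha\in(0,1)$ has density in $[c_0,C_0]$. Here $0<c_0<1<C_0$. The density need not be smooth. The effect may be a value-added, a random slope or a unit's marginal effect in a nonlinear model.

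Use the corrections (3.2) with $\hat\alpha_t=A(\bar W_t)$, and set
$$J=\max\{j:N_j\ge2^{j/2}\},\qquad\hat\rho^2=\sum_{j\le J}2^{-j/2}/N_j .$$
Let $\hat F(z)$ and $\hat H(z)$ be the estimator (6.1) for $r=\mathbf 1\{\alpha\le z\}$ and $r=(z-\alpha)_+$, respectively. Let $\hat z_\varphi$ be the smallest multiple of $\hat\rho$ in $[0,1]$ at which $\hat F\ge\varphi$, or $1$ if there is none.

For the policy parameter we cross-fit, as in Chernozhukov et al. (2018). Split the units into two halves. Compute $\hat z_\varphi$ from one half and $\hat H(\hat z_\varphi)-\varphi\hat z_\varphi$ from the other. Exchange the halves and average to obtain $\hat\psi_\varphi$.

For $m=1,2$, define
$$\rho_{n,m}=\begin{cases}n^{-1/2},&a<m-\tfrac12,\\(\log n/n)^{1/2},&a=m-\tfrac12,\\n^{-m/(2a+1)},&a>m-\tfrac12.\end{cases}$$

**Theorem 5.** *Fix $a>0$ and $z,\varphi\in(0,1)$.*

*(i) Uniformly over $\mathcal P$, the errors $\hat F(z)-F(z)$ and $\hat z_\varphi-z_\varphi$ are $O_p(\rho_{n,1})$, and $\hat\psi_\varphi-\psi_\varphi=O_p(\rho_{n,2})$.*

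*(ii) These rates cannot be improved in any model satisfying Assumptions 1 and 3 with $\mathcal A=(0,1)$, even if $G$ is known. For large $n$ and any estimator, some density in $[c_0,C_0]$ makes the error at least $c$ times the stated rate with probability at least $1/4$.*

*(iii) Fix a distribution in $\mathcal P$. If $a<1/2$, then $\sqrt n(\hat F(z)-F(z))$ converges to a centered normal distribution. If $a<3/2$, so does $\sqrt n(\hat\psi_\varphi-\psi_\varphi)$. The variances are consistently estimated by $\hat\sigma^2$, averaged over the two halves in the second case.*

**Remark 3.** The quantile is a nuisance parameter for $\psi_\varphi$, and (3.1) is orthogonal to it. The condition $a<3/2$ is exactly the condition for the quantile to be estimable faster than $n^{-1/4}$. The familiar rate requirement of debiased machine learning is thus also necessary in this problem.

### 7.2. Fixed-Effects Probit

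**Proposition 1.** *Let Assumption 1 hold. Given $U$, let $(y_t,X_t)$ be iid with $\mathbb P(y_t=1\mid X_t,U)=\Phi(\alpha+X_t'\theta)$. Suppose that $X_t$ and $(\alpha,\theta)$ lie in known compact sets. Suppose also that the conditional second-moment matrix of $(1,X_t')'$ given $U$ has eigenvalues above a known positive constant.*

*Then, for every $a>0$ and every infinitely differentiable $h$, the parameter $\mathbb E[h(\alpha,\theta)]$ has a relevant orthogonal moment and a root-$n$ asymptotically normal estimator.*

This covers the components of $\theta$ and average effects at any given covariate value. The proof applies equally to the logit. If $a<2$, independence over time can be replaced by stationarity and Assumption 2(ii), so $X_t$ may include lagged outcomes.

### 7.3. Endogenous Panel Length

Units may leave because of their past performance, which makes $T$ dependent on $\alpha$. The augmentation of Robins, Rotnitzky and Zhao (1995) then applies to our corrections.

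**Proposition 2.** *Replace Assumption 1 by the condition that $\pi_t=\mathbb P(T\ge t\mid U,Y_1,Y_2,\dots)$ depends only on $Y_1,\dots,Y_{t-1}$ and satisfies $\pi_t\ge ct^{-a}$. Let $\Delta$ be a scheme for $r$. Put $D=\sum_j\Delta_j$, $D_t=\mathbb E[D\mid Y_1,\dots,Y_t]$ and $D_0=\psi_0$. Then*
$$g=\sum_{t\ge1}\mathbf 1\{T\ge t\}(D_t-D_{t-1})/\pi_t$$
*belongs to $L_2$, satisfies $\mathbb E[g\mid U]=r-\psi_0$, and is uncorrelated with all scores of the attrition probabilities.*

Attrition may also depend directly on the UH. Suppose that $T=\lfloor T^*\rfloor$ for an observed duration $T^*\ge1$ following the mixed proportional hazard model
$$\mathbb P(T^*\ge t\mid U,Y_1,Y_2,\dots)=t^{-\lambda(U)},\qquad0<\lambda(U)\le\Lambda,\tag{7.1}$$
with $\Lambda$ known. The joint distribution of $\lambda$ and $\alpha$ is unrestricted, as in a fixed effects approach.

**Proposition 3.** *Replace Assumption 1 by (7.1). For every $\gamma>0$ there is $k=k(\gamma,\Lambda)$ with the following property. Under Assumption 2(i)–(ii), if $R$ is $k$-smooth and $\mathbb ER(\mu)^2\le C$, then $\mathbb E[R(\mu)]$ can be estimated with root mean squared error $O(n^{-1/2+\gamma})$.*

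*Under Assumption 2 with $q=1$ and $k=2$, the value $F(z)$ can be estimated with root mean squared error $O(n^{-\kappa})$ for some $\kappa=\kappa(\Lambda)>0$.*

## 8. Concluding Remarks

With exogenous panel lengths that have a power tail, the existence of orthogonal moments comes down to comparing two numbers: the smoothness of the functional and the tail index of the length. The comparison is the same in every regular model, and one distribution-free construction achieves it. In particular, the policy parameter that has no orthogonal moment in a balanced Gaussian panel admits standard inference in unbalanced panels of finite mean length, without knowledge of the error distribution.

Two questions remain. Our estimators attain the optimal rates, but we have not shown that they attain the efficiency bound. We have also not determined the optimal rates when length depends directly on the UH.

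# Supplementary Appendix

## A. Preliminary Results

We use four standard facts.

**(F1)** If a path is differentiable in quadratic mean with score $s$, and $\mathbb E_\tau g^2$ is bounded near $\tau=0$, then $d\mathbb E_\tau g/d\tau=\mathbb E[gs]$ (Ibragimov and Khasminskii, 1981, Lemma I.7.2).

**(F2)** Differentiability in quadratic mean passes from latent to observed data. The observed score is the conditional mean of the latent score (van der Vaart, 1998, Section 25.5.2).

**(F3)** A bounded Lipschitz domain has a linear extension operator that is bounded from its Sobolev space of order $k$, defined by weak derivatives, into $H^k(\mathbb R^q)$, simultaneously for all integers $k\ge0$ (Stein, 1970, Chapter VI, Theorem 5).

**(F4)** Suppose $\chi^2(P_1,P_0)\le1/(4n)$. Then the $n$-fold products are at total variation distance at most $\frac12(e^{1/4}-1)^{1/2}<\frac12$. Hence, under one of the two distributions, any estimator errs by at least $|\psi(P_1)-\psi(P_0)|/2$ with probability at least $1/4$.

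For $x_j\ge0$, Young's convolution inequality with kernel $2^{-|j|a/2}$ gives
$$\sum_{j\le l}2^{ja}x_jx_l+\sum_j2^{ja}\Big(\sum_{l\ge j}x_l\Big)^2\le C\sum_j2^{ja}x_j^2.\tag{A.1}$$

**Lemma A.1.** *If $Q$ is a polynomial of degree below $k$, then $\mathcal D_jQ=0$ for all values of $x_1,\dots,x_M$.*

**Proof of Lemma A.1:** By construction, $\sum_id_i2^{-il}=0$ for $l=0,\dots,k-2$. The case $l=0$ handles constants. Let $Q(x)=B(x,\dots,x)$ for an $e$-linear form $B$, where $1\le e\le k-1$. The average of $Q(\bar x_S)$ over $|S|=m$ is
$$m^{-e}\sum_{b_1,\dots,b_e}B(x_{b_1},\dots,x_{b_e})\frac{m(m-1)\cdots(m-u+1)}{M(M-1)\cdots(M-u+1)},$$
where $u\in\{1,\dots,e\}$ is the number of distinct indices among $b_1,\dots,b_e$. This is a polynomial in $1/m$ of degree at most $e-1\le k-2$. Setting $m=2^i$ and summing against $d_i$ gives zero. ∎

The next lemma is a form of the maximal inequality of Peetre (1975).

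**Lemma A.2.** *Let $h\in L^2(\mathbb R^q)$ have Fourier transform supported in $\{|\xi|\le\Omega\}$. Put $h^*(\alpha)=\sup_z|h(\alpha+z)|(1+\Omega|z|)^{-q}$. Then $\|h^*\|_{L^2}\le C\|h\|_{L^2}$, where $C$ depends only on $q$.*

**Proof of Lemma A.2:** By scaling, take $\Omega=1$. Then $h=h*\phi$ for a fixed Schwartz function $\phi$, so
$$|h(\alpha+z)|^2\le C\int|h(\alpha+v)|^2|\phi(z-v)|\,dv .$$
Since $1+|v|\le(1+|z|)(1+|z-v|)$, we have $|\phi(z-v)|(1+|z|)^{-2q}\le C(1+|v|)^{-2q}$. Thus $h^*(\alpha)^2\le C\int|h(\alpha+v)|^2(1+|v|)^{-2q}dv$. Integrate over $\alpha$. ∎

## B. Proofs of Main Results

**Proof of Lemma 1:** Given $U$, the average $\bar x_S$ with $|S|=2^i$ has the law of $\bar W_{2^{i+j-1}}$. For $k=2$ this requires only stationarity. Since $d_i=\omega_{i-1}-\omega_i$, with $\omega_{-1}=\omega_{k-1}=0$, we obtain $\mathbb E[\mathcal D_jQ\mid U]=\mathbb E[\mathcal J_jQ-\mathcal J_{j-1}Q\mid U]$. Therefore
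$$\sum_{j\le J}\mathbb E[\Delta_j\mid U]=\mathbb E[\mathcal J_JR_J\mid U].\tag{B.1}$$

A bounded number of averages of $W$ enter $\Delta_j$. Let $\zeta_j$ be one plus $2^{j/2}$ times their largest distance from $\mu$. Assumption 2(i)–(ii) gives $\mathbb E[\zeta_j^p\mid U]\le C$. All these averages lie in the ball $K_j$ with center $\mu$ and radius $2^{-j/2}\zeta_j$.

Let $h$ be as in Lemma A.2 with $\Omega=2^{j/2}$. Since $A$ is Lipschitz, $|h\circ A|\le Ch^*(\alpha)\zeta_j^q$ on $K_j$. Condition on $U$, and then use the bounded density of $\alpha$ and Lemma A.2, to get
$$\Big\|\zeta_j^k\sup_{K_j}|h\circ A|\Big\|_2\le C\|h\|_{L^2}.\tag{B.2}$$

This applies to $r_j-r_{j-1}$ and to all derivatives of $r_j$ and $r_{j-1}$. By Lemma A.1 we may subtract from $Q$ its Taylor polynomial of degree $k-1$ at $\mu$, so
$$|\mathcal D_jQ|\le C2^{-jk/2}\zeta_j^k\sup_{K_j}\|\nabla^kQ\|.$$
The chain rule gives $\|\nabla^k(h\circ A)\|\le C\sum_{1\le|\nu|\le k}|(\partial^\nu h)\circ A|$. Let $C_R$ bound the derivatives of $R$. Then (B.2) yields
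$$\begin{aligned}\|\mathcal J_j(R_j-R_{j-1})\|_2&\le C\|r_j-r_{j-1}\|_{L^2},\\\|\mathcal D_jR_{j-1}\|_2&\le C2^{-jk/2}(\|r_{j-1}\|_{H^k}+C_R),\\\|\mathcal J_jR_j-R_j(\mu)\|_2&\le C2^{-j/2}(\|r_j\|_{H^1}+C_R).\end{aligned}$$
The last line uses $\sum_i\omega_i=1$ and the mean value theorem. It also gives $\|\Delta_0\|_2\le C(\|r\|_{L^2}+C_R+\|R(\mu)\|_2)$.

By Plancherel's theorem, $\sum_j2^{ja}\|r_j-r_{j-1}\|_{L^2}^2\le C\|r\|_{H^a}^2$. Since $k>a$,
$$\sum_j2^{j(a-k)}\|r_j\|_{H^k}^2=\int|\hat r|^2(1+|\xi|^2)^k\sum_{j\ge0:\,2^j\ge|\xi|^2}2^{j(a-k)}\,d\xi\le C\|r\|_{H^a}^2 .$$
This proves the norm bounds. If $r=0$, (B.2) is not used, so neither is Assumption 2(iv).

Finally, $2^{-j/2}\|r_j\|_{H^1}\to0$ by dominated convergence, and $r_j(\alpha)\to r(\alpha)$ in mean square. Hence (B.1) converges to $r(\alpha)+R(\mu)$. ∎

**Proof of Theorem 1(i):** Take any scheme and let $g=g(Z,\psi_0)$. By Assumption 1, for $j\le l$ the covariance of the $j$th and $l$th terms of $g$ is $\operatorname{Cov}(\Delta_j,\Delta_l)/G(t_j)$. By (A.1), the series converges in $L_2$ and $\mathbb Eg^2\le C\|\Delta\|_a^2$. Taking conditional expectations term by term gives (4.1).

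Now use the scheme of Lemma 1. The equation $\mathbb E[g\mid T]=0$ settles the paths that vary the law of $T$. Along any other path, the same statistics remain a scheme, with uniformly bounded norm. Hence $\mathbb E_\tau g=\psi_\tau-\psi_0$, and $\mathbb E_\tau g^2$ is bounded by the same calculation. Apply (F1). ∎

**Proof of Theorem 1(ii):** Let $L_t=\prod_{s\le t}f(Y_s\mid\alpha)$. We first show that
$$\mathbb E[(\partial^\nu L_t/L_t)^2\mid\alpha]\le C_\nu t^{|\nu|}.\tag{B.3}$$
By Assumption 3(i), every derivative of $f$ is bounded in $L^1$. So $\alpha\mapsto f(\cdot\mid\alpha)$ is smooth into $L^1$, and $\int\partial^\nu f=0$ for $\nu\ne0$.

For $\nu\neq0$, Leibniz's rule gives $\partial^\nu L_t/L_t=\sum_SQ_S$, the sum running over nonempty $S\subset\{1,\dots,t\}$ with $|S|\le|\nu|$. Each $Q_S$ is a sum of a bounded number of products $\prod_{s\in S}(\partial^{\nu_s}f/f)(Y_s)$, with every $\nu_s\ne0$. The factors are independent and centered given $\alpha$. Thus the $Q_S$ are uncorrelated and have bounded second moments. There are at most $Ct^{|\nu|}$ of them, which proves (B.3).

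Let $B_l=\{2^l\le T<2^{l+1}\}$, $h_l(\alpha)=\mathbb E[g\mathbf 1_{B_l}\mid\alpha]$ and $e_l=\|g\mathbf 1_{B_l}\|_2$. By Fubini's theorem, $h_l$ has weak derivatives $\mathbb E[g\mathbf 1_{B_l}\partial^\nu L_T/L_T\mid\alpha]$. The Cauchy–Schwarz inequality, which also justifies the use of Fubini's theorem, gives
$$|\partial^\nu h_l(\alpha)|^2\le C2^{l(|\nu|-a)}\,\mathbb E[g^2\mathbf 1_{B_l}\mid\alpha].$$
Fix an integer $k>a$. Integrate over $\mathcal A$, using $\eta_0\ge c$, and extend $h_l$ to $\mathbb R^q$ by (F3). The extension satisfies $\|h_l\|_{L^2}^2\le C2^{-la}e_l^2$ and $\|h_l\|_{H^k}^2\le C2^{l(k-a)}e_l^2$. With $v_l(\xi)=2^{la}(1+2^{-l}|\xi|^2)^k$, these bounds give $\int v_l|\hat h_l|^2\le Ce_l^2$.

Since $0<a<k$, splitting the sum at $2^l\approx1+|\xi|^2$ shows that $\sum_l1/v_l(\xi)\le C(1+|\xi|^2)^{-a}$. Hence
$$\int(1+|\xi|^2)^a\Big|\sum_l\hat h_l\Big|^2\le C\sum_l\int v_l|\hat h_l|^2\le C\sum_le_l^2=C\|g\|_2^2 .$$
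On $\mathcal A$, the sum $\sum_lh_l$ equals $\mathbb E[g\mid\alpha]$. ∎

**Proof of Corollary 1:** We first verify Assumption 2 for every $k$. Let $K$ be a compact neighborhood of the closure of $\mathcal A$ on which Assumption 3(i)–(ii) holds. At each point of $K$, the $q$ partial derivatives of $f$ are linearly independent in $L^1$. So there are $q$ bounded functions of $Y_1$ whose means form a diffeomorphism on a neighborhood of that point. Cover $K$ by finitely many such neighborhoods.

The pairs of points of $K$ that share none of these neighborhoods form a compact set. Each such pair is separated by the mean of an indicator, and by continuity finitely many indicators separate them all. Collect all these functions in $w$. Then $\alpha\mapsto\mathbb E[w(Y_1)\mid\alpha]$ is a smooth embedding of the interior of $K$. Its inverse, restricted to the image of the closure of $\mathcal A$, extends to a smooth compactly supported map $A$. Since $w$ is bounded, Assumption 2 holds.

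Now (c) implies (a) by Theorem 1(i), applied to an extension of $r$. It implies (b) by Lemma 1 and the mean squared error bound of Theorem 4. Also, (a) implies (c) by (4.1) and Theorem 1(ii). Both parts of Theorem 1, applied to $r-\psi_0$, give the statement on the efficiency bound.

It remains to show that (b) implies (c). For bounded $b$ with $\mathbb Eb(\alpha)=0$, put $Sb=\mathbb E[b(\alpha)\mid Z]$. Suppose that $|\mathbb E[rb]|\le C\|Sb\|_2$ for all such $b$. The Riesz representation theorem then gives $g\in L_2$ with $\mathbb E[gb]=\mathbb E[rb]$ for all $b$. So $\mathbb E[g\mid\alpha]-r$ is constant, and (c) follows from Theorem 1(ii).

Thus, if (c) fails, for every $L$ there is $b$ with $\|Sb\|_2\le1/2$ and $\mathbb E[rb]\ge2L$. The density $\eta_0(1+b/\sqrt n)$ gives a distribution of $Z$ at $\chi^2$ distance $\|Sb\|_2^2/n$ from the truth. By (F4), every estimator errs by at least $L/\sqrt n$ with probability at least $1/4$ at one of the two densities. Since $L$ is arbitrary, (b) fails. ∎

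**Proof of Theorem 2:** For $a<2$, Assumption 2 holds with $k=2$, and the submodel with iid standard normal errors satisfies Assumption 3. The claim follows from Theorem 1. For $a\ge2$ and affine $r$, the moment $r(Y_1)-\psi_0$ works.

Conversely, let $a\ge2$, let $g$ be a relevant orthogonal moment, and fix $u\in C_c^\infty(\mathcal A)$. The path $\eta_0+\tau u''/2$ has the bounded score $s=\mathbb E[u''/(2\eta_0)\mid Z]$. Along it, $\mathbb E[gs]=\frac12\int ru''$.

For an integer $L$, consider a second path that keeps $\eta_0$ and sets
$$\gamma_h(\alpha)=\mathbf 1\{h=0\}+\tau\frac{u(\alpha)}{\eta_0(\alpha)}\mathbf 1\{|h|\le L\}.$$
For small $|\tau|$, all the resulting covariance matrices have eigenvalues in $[1/2,3/2]$. Given $(\alpha,T)$, the Fisher information for $\tau$ is then at most $C_LT$. Since $\mathbb ET<\infty$, the path is differentiable in quadratic mean. By (F2), its score is
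$$s_L=\mathbb E\Big[\frac{u}{2\eta_0}(\varepsilon'\Gamma\varepsilon-T)\,\Big|\,Z\Big],\qquad\Gamma=(\mathbf 1\{|t-t'|\le L\})_{t,t'\le T}.$$
The functional is constant along this path, so $\mathbb E[gs_L]=0$.

On $\{T\le L\}$ every entry of $\Gamma$ is one. There $\varepsilon'\Gamma\varepsilon-T=\partial_\alpha^2L_T/L_T$, where $L_T$ is the Gaussian likelihood. Integrating by parts twice in $\alpha$ shows that $s_L=s$ on this event. On the complement, $\operatorname{Var}(\varepsilon'\Gamma\varepsilon\mid T)=2\operatorname{tr}\Gamma^2\le2T(2L+1)$, so
$$\mathbb E[s_L^2\mathbf 1\{T>L\}]\le CL\,\mathbb E[T\mathbf 1\{T>L\}]\le CL^{2-a}\le C .$$
It follows that
$$\tfrac12\Big|\int ru''\Big|=\big|\mathbb E[g(s-s_L)]\big|\le C\|g\mathbf 1\{T>L\}\|_2\to0\quad\text{as }L\to\infty .$$
So $r''=0$ in the sense of distributions, and $r$ is affine. ∎

**Proof of Theorem 3:** Put $t_j=2^j$, $m_j=\mathbb E[r\mid Y_1,\dots,Y_{2^j}]$ and $V_j=\|r-m_j\|_2^2$. Suppose $\sum_j2^{ja}V_j<\infty$. Then $\Delta_0=m_0$ and $\Delta_j=m_j-m_{j-1}$ form a scheme for $r$, because $\mathbb E\Delta_j^2\le V_{j-1}$ and $m_j\to r$. The first paragraph of the proof of Theorem 1(i) gives a solution of (4.1).

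Conversely, let $g$ solve (4.1), and define $e_l$ as in the proof of Theorem 1(ii). Put
$$u_l=\sum_{2^l\le t<2^{l+1}}\mathbb P(T=t)\,g(t,Y_1,\dots,Y_t).$$
Then $r-\psi_0=\sum_l\mathbb E[u_l\mid U]$, and $\|u_l\|_2\le C2^{-la/2}e_l$ by the Cauchy–Schwarz inequality.

We predict $r$ from $2^j$ observations. For $l<j$, predict $\mathbb E[u_l\mid U]$ by averaging $u_l$ over $2^{j-l-1}$ disjoint blocks. The error has norm at most $2^{(l+1-j)/2}\|u_l\|_2$. For $l\ge j$, predict it by zero. Since $m_j$ is the best predictor,
$$2^{ja/2}V_j^{1/2}\le C\sum_{l<j}2^{-(j-l)(1-a)/2}e_l+C\sum_{l\ge j}2^{-(l-j)a/2}e_l .$$
As $0<a<1$, Young's inequality gives $\sum_j2^{ja}V_j\le C\sum_le_l^2<\infty$. ∎

**Proof of Theorem 4:** Let $\mathbf T=(T_1,\dots,T_n)$. For later use, allow $J$ to be any function of $\mathbf T$ that retains only nonempty levels and tends to infinity in probability. Put $E_n=\sqrt n\sum_{j\le J}(\hat\delta_j-\delta_j)$.

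Given $\mathbf T$, each $\hat\delta_j$ is unbiased. The subsamples are nested, so $\operatorname{Cov}(\hat\delta_j,\hat\delta_l\mid\mathbf T)=\operatorname{Cov}(\Delta_j,\Delta_l)/N_j$ for $j\le l$. Also $\mathbb E[(\Delta_{ij}-\hat\delta_j)^2\mid\mathbf T]\le\mathbb E\Delta_j^2$ when $I_{ij}=1$. Expanding the squares gives
$$\max\big\{\mathbb E[E_n^2\mid\mathbf T],\ \mathbb E[\hat\sigma^2\mid\mathbf T]\big\}\le2n\sum_{j\le l\le J}\frac{\|\Delta_j\|_2\|\Delta_l\|_2}{N_j}.\tag{B.4}$$
Since $N_j$ is binomial, $\mathbb E[\mathbf 1\{N_j\ge1\}/N_j]\le2\mathbb E[1/(N_j+1)]\le2/(nG(t_j))$. By (A.1), the right side of (B.4) has mean at most $C\|\Delta\|_a^2$.

If only the levels $j\le J_0$ are kept, with $J_0$ fixed, the law of large numbers gives
$$E_n=n^{-1/2}\sum_ig(Z_i,\psi_0)+o_p(1),\qquad\hat\sigma\to_p\sigma,\tag{B.5}$$
with $g$ and $\sigma$ truncated in the same way. Now $E_n$ and $g$ are linear in $\Delta$, and $\hat\sigma$ is a seminorm in $\Delta$. By (B.4), the levels $j>J_0$ contribute at most $C\sum_{j>J_0}2^{ja}\mathbb E\Delta_j^2$ in mean square to each, uniformly in $n$. Letting $J_0\to\infty$ proves (B.5) for the full scheme.

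When all nonempty levels are used, the remaining error is $\sum_j\delta_j\mathbf 1\{N_j=0\}$. Its root mean square, multiplied by $\sqrt n$, is at most
$$\sum_j\big(2^{ja/2}|\delta_j|\big)\,(n2^{-ja})^{1/2}\exp(-cn2^{-ja}).$$
The first factor is bounded by $\|\Delta\|_a$ and tends to zero as $j\to\infty$. The remaining weights have a sum that is bounded uniformly in $n$, and each tends to zero as $n\to\infty$. The expression is therefore at most $C\|\Delta\|_a$ and tends to zero. The central limit theorem completes the proof. ∎

## C. Proofs for the Examples

**Proof of Theorem 5:** Let $m=1$ refer to the indicator and $m=2$ to the hinge, with threshold $z\in[0,1]$.

*Size of the corrections.* For $j\ge1$, let $\xi_j$ be the larger distance from $\mu$ of the two half-panel means. If $|\alpha-z|>C\xi_j$, all three estimates in (3.2) lie on the same side of $z$. Then $\Delta_j=0$ for the indicator, and $|\Delta_j|\le C\xi_j^2$ for the hinge, by Taylor's theorem for $A$. Otherwise $|\Delta_j|\le C\xi_j^{m-1}$. For $e=0,1,2$, Markov's inequality and the bounded density give
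$$\mathbb E[\xi_j^e\mathbf 1\{|\alpha-z|\le C\xi_j\}]\le C2^{-je/2}\int\min\{1,2^{-j}x^{-2}\}\,dx\le C2^{-j(e+1)/2}.$$
Hence, uniformly in $z$ and for all $j\ge0$,
$$\mathbb E|\Delta_j|\le C2^{-jm/2},\qquad\mathbb E\Delta_j^2\le C2^{-j(m-1/2)}.\tag{C.1}$$
By stationarity, $\sum_{j\le J}\mathbb E[\Delta_j\mid U]=\mathbb E[r(\hat\alpha_{2^J})\mid U]$, which converges to $r(\alpha)$ in mean square.

*Part (i).* Define $J_n$ by $2^{J_n}=n^{2/(2a+1)}$. For any fixed $L$, Chebyshev's inequality and a union bound show that, with probability tending to one, $N_j\asymp n2^{-ja}$ for all $j\le J_n+L$. On that event $N_j2^{-j/2}\asymp2^{(J_n-j)(a+1/2)}$. Since $N_j2^{-j/2}$ is nonincreasing in $j$, we have $|J-J_n|\le L$ if $L$ is a large enough constant. It follows that $\hat\rho\asymp\rho_{n,1}$. We condition on lengths in this event.

By (C.1), (B.4) and (A.1), the mean squared error of $\hat F(z)$ or $\hat H(z)$ is at most
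$$C2^{-Jm}+\frac Cn\sum_{j\le J}2^{j(a-m+1/2)}\le C\rho_{n,m}^2,\tag{C.2}$$
uniformly in $z$. This settles the CDF.

For the quantile, use $|F(z)-\varphi|\ge c_0|z-z_\varphi|$ and let $K\ge1$. If $\hat z_\varphi<z_\varphi-K\hat\rho$, then $\hat F\ge\varphi$ at some grid point below $z_\varphi-K\hat\rho$. By (C.2), Markov's inequality and a union bound, this has probability at most $C\sum_{i\ge0}(K+i)^{-2}\le C/K$. If $\hat z_\varphi>z_\varphi+(K+1)\hat\rho$, then $\hat F<\varphi$ at the first grid point above $z_\varphi+K\hat\rho$. This has probability at most $C/K^2$. So $\hat z_\varphi-z_\varphi=O_p(\rho_{n,1})$.

For the policy parameter, let $H(z)=\mathbb E(z-\alpha)_+$. The derivative of $H(z)-\varphi z$ is $F(z)-\varphi$, so
$$0\le H(z)-\varphi z-\psi_\varphi\le C_0(z-z_\varphi)^2/2.\tag{C.3}$$
Apply (C.2) conditionally on the half that produces $\hat z_\varphi$. The total error is $O_p(\rho_{n,2}+\rho_{n,1}^2)=O_p(\rho_{n,2})$.

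*Part (iii).* If $a<m-1/2$, then (C.1) shows that $\Delta$ is a scheme. The truncation bias is $O_p(n^{-m/(2a+1)})=o_p(n^{-1/2})$. So (B.5) gives the claim for $\hat F(z)$ and for $\hat H(z_\varphi)$.

Write $\Delta^z$ for the hinge scheme at threshold $z$. Since $|\Delta_j^z-\Delta_j^{z_\varphi}|\le2|z-z_\varphi|$, (C.1) and dominated convergence give $\|\Delta^z-\Delta^{z_\varphi}\|_a\to0$ as $z\to z_\varphi$. Apply (B.4) to this difference, conditionally on the other half. Replacing $z_\varphi$ by $\hat z_\varphi$ then changes $E_n$ and $\hat\sigma$ by $o_p(1)$. The term (C.3) is $O_p(\rho_{n,1}^2)=o_p(n^{-1/2})$ because $a<3/2$. Averaging the expansions (B.5) of the two halves proves the claim.

*Part (ii).* Take $\eta_0=1$ and $\eta_1=1+b$, where $b$ is smooth, compactly supported in $(0,1)$, and integrates to zero. With $g=\mathbb E[b(\alpha)\mid Z]$, the $\chi^2$ distance between the two distributions of $Z$ is $\|g\|_2^2$. By Theorem 1(ii),
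$$\|g\|_2^2=\int b(\alpha)\,\mathbb E[g\mid\alpha]\,d\alpha\le C\|b\|_{H^{-a}}\|g\|_2 .$$
Hence $\chi^2\le C\|b\|_{H^{-a}}^2$.

Choose an even smooth function $v$ supported in $[-1,1]$, with $v(0)=1$ and $|\hat v(\xi)|\le C|\xi|^{a}$. A normalized high even derivative of a suitable even bump will do. For the quantile and the policy parameter, take $z=\varphi$. For a finite set $\mathcal H$ of small scales, let
$$B(\alpha)=\epsilon\sum_{h\in\mathcal H}v\Big(\frac{\alpha-z}h\Big),\qquad b=B^{(m)} .$$

For $m=1$, the perturbation changes $F(z)$ by $B(z)=\epsilon|\mathcal H|$, and it moves the quantile by at least $B(z)/C_0$. For $m=2$, the quantile does not move because $B'(z)=0$. The policy parameter then changes by $\int(z-\alpha)_+B''(\alpha)\,d\alpha=B(z)$.

We have $\|b\|_{H^{-a}}^2\le\int|\xi|^{2m-2a}|\hat B|^2$. For a single scale $h$, this is at most $C\epsilon^2h^{2a+1-2m}$. Let $\kappa>0$ be a small constant, and fix $h_0<\min(z,1-z)$.

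- If $a<m-1/2$, take $\mathcal H=\{h_0\}$ and $\epsilon=\kappa n^{-1/2}$.
- If $a>m-1/2$, take the single scale $h=n^{-1/(2a+1)}$ and $\epsilon=\kappa h^m$.
- If $a=m-1/2$, let $\mathcal H$ be the powers of two in $[n^{-1/(4m)},h_0]$, so that $|\mathcal H|\asymp\log n$. Take $\epsilon=\kappa(n|\mathcal H|)^{-1/2}$. Since $\sum_{h\in\mathcal H}|h\xi||\hat v(h\xi)|\le C$ for all $\xi$,
$$\int|\xi||\hat B|^2\le C\epsilon^2\sum_{h\in\mathcal H}\int h|\hat v(h\xi)|\,d\xi\le C\epsilon^2|\mathcal H| .$$

In each case $\chi^2\le C\kappa^2/n$, $\sup|b|\le C\kappa$ and $B(z)\asymp\kappa\rho_{n,m}$. For small $\kappa$, the density $\eta_1$ lies in $[c_0,C_0]$ and (F4) applies. ∎

**Proof of Proposition 1:** Fix an integer $k\ge2$ with $k>a$. Let $\mathcal B$ be an open ball containing the parameter set. Take as Hilbert space a Sobolev space on $\mathcal B$ of order high enough to embed in $C^{k+2}(\overline{\mathcal B})$. Let $w(Y_t)$ be the one-period log-likelihood, viewed as a function on $\mathcal B$. Its values lie in a compact set. So Assumption 2(ii) holds, and the closure $K$ of the set of possible means $\mu$ is compact.

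The second derivative of $\log\Phi$ is negative. By the eigenvalue condition, every element of $K$ has Hessian at most $-cI$ on $\overline{\mathcal B}$. Each also has a critical point in the parameter set, and for $\mu=\mathbb E[W_1\mid U]$ that point is $(\alpha,\theta)$. By the implicit function theorem, the maximizer is a $C^k$ function on a neighborhood of $K$.

Compose this function with $h$. Cover $K$ by finitely many balls on whose doubles the composition and its first $k$ derivatives are bounded. Using smooth functions of the squared distances to their centers, construct a cutoff that equals one on $K$ and is supported in the doubled balls. Multiplying by it gives a bounded $k$-smooth $R$ with $R(\mu)=h(\alpha,\theta)$. Apply Theorem 1(i) with $r=0$, and Theorem 4. ∎

**Proof of Proposition 2:** Conditioning on the full history and using the martingale property shows that the terms of $g$ are uncorrelated. Their second moments are $\mathbb E[(D_t-D_{t-1})^2/\pi_t]$. Since $\sum_{l\le j}\Delta_l$ depends only on the first $t_j$ observations, $\|D-D_{t_j}\|_2\le\sum_{l>j}\|\Delta_l\|_2$. Grouping the terms with $t_j<t\le t_{j+1}$ and using (A.1),
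$$\mathbb Eg^2\le C\|D\|_2^2+C\sum_j2^{ja}\|D-D_{t_j}\|_2^2\le C\|\Delta\|_a^2 .$$
Also $\mathbb E[g\mid U,Y_1,Y_2,\dots]=D-\psi_0$, so $\mathbb E[g\mid U]=r-\psi_0$.

The attrition scores lie in the closed span of the variables
$$h(Y_1,\dots,Y_s)\,\mathbf 1\{T\ge s\}\big(\mathbf 1\{T>s\}-\pi_{s+1}/\pi_s\big),\qquad h\text{ bounded}.$$
For $t\le s$, the product of such a variable with the $t$th term of $g$ has mean zero given the history and $\{T\ge s\}$. For $t>s$, its mean is $\mathbb E[h(1-\pi_{s+1}/\pi_s)(D_t-D_{t-1})]$, which vanishes by the martingale property. ∎

**Proof of Proposition 3:** We construct weights that use only long units but have conditional mean close to one for every $\lambda$. Choose $h>0$ with $2\sqrt{h\Lambda}=3^{-1/\gamma}$. Given $t\ge1$ and $\epsilon\in(0,1)$, put $K=\lceil h^{-1}\log t\rceil$ and $N=2K+\lceil\gamma\log_3(1/\epsilon)\rceil$. Write
$$\mathbb P(\operatorname{Bin}(N,x)\ge K)=\sum_{i=K}^Nb_ix^i,\qquad\Omega=\sum_{i=K}^Nb_i\mathbf 1\{T^*\ge e^{hi}\}.$$
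Then $\Omega=0$ unless $T^*\ge t$. Expanding the binomial probabilities gives
$$|\Omega|\le\sum_i|b_i|\le3^N\le27\,t^{C_1}\epsilon^{-\gamma},\qquad C_1=2h^{-1}\log3 .$$
By (7.1), $\mathbb E[\Omega\mid U,Y_1,Y_2,\dots]$ is the binomial probability at $x=e^{-h\lambda}$. Fewer than $K$ successes require at least $N/2$ failures. So this probability differs from one by at most $2^N(h\Lambda)^{N/2}=3^{-N/\gamma}\le\epsilon$.

For the first claim, take an integer $k\ge\max(2,2C_1/\gamma)$. Choose $j$ with $2^j\asymp n^{1/k}$, and set $t=t_j$ and $\epsilon=n^{-1/2}$. Use the sample mean of $\Omega\,\mathcal J_jR$. The case $r=0$ of Lemma 1 does not involve the law of $T$, and it bounds the bias by $C(\epsilon+2^{-jk/2})\le Cn^{-1/2}$. The standard deviation is at most $Cn^{-1/2+C_1/k+\gamma/2}\le Cn^{-1/2+\gamma}$.

For the second claim, take $\gamma=1/2$, $\epsilon=n^{-1/4}$ and an integer $t\asymp n^{1/(4C_1)}$. Use the sample mean of $\Omega\,\mathbf 1\{A(\bar W_t)\le z\}$. By the calculation leading to (C.1), its bias is at most $C(\epsilon+t^{-1/2})$. Its standard deviation is at most $Cn^{-1/8}$. ∎
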